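\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}

\newcommand\R{{\mathbb{R}}}
\newcommand\CN{{\mathcal N}}
\newcommand\CO{{\mathcal O}}
\newcommand\supp{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[A counterexample to the Stein--Córdoba conjectures]{A counterexample to the weighted conjectures of Stein and Córdoba for Bochner--Riesz multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Bochner--Riesz multipliers of small positive order are not controlled by the Kakeya maximal function. For $n\geq 2$, the operator $S^\lambda$ on $\R^n$ does not map $L^2((\CN w^s)^{1/s})$ to $L^{2,\infty}(w)$ uniformly in the weight $w$ when $\lambda\geq 0$ and $s-1\geq 0$ are small. Here $\CN$ is the maximal operator over all rectangles. This disproves Córdoba's conjecture, and Stein's conjecture for the disc multiplier in its form with $s>1$. The same example shows that the Mizohata--Takeuchi inequality fails by a power of the radius for every $C^3$ hypersurface that is not flat, including the sphere, the paraboloid and the cone. The proof amplifies a planar configuration of Cairo by means of totally real number fields of bounded root discriminant.
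\end{abstract}

\maketitle

\section{Introduction}

For $\lambda\geq 0$ and $n \geq 2$, let $S^\lambda$ be the Bochner--Riesz operator on $\R^n$, given by
$$
\widehat{S^\lambda f}(\xi)=(1-|\xi|^2)_+^\lambda\widehat f(\xi).
$$
In 1971, Fefferman \cite{Fef} used a Besicovitch set to prove that the disc multiplier $S^0$ is unbounded on $L^p$ for $p\neq 2$. Since then it has been expected that maximal averages over long thin rectangles govern $S^\lambda$ in the way that averages over cubes govern singular integrals. For a Calderón--Zygmund operator $T$ this principle is expressed by the inequality of Córdoba and Fefferman \cite{CF},\footnote{A weight is a non-negative locally integrable function. We write $e(t)=e^{2\pi it}$, and $X\lesssim Y$ if $X\leq CY$. Implicit constants never depend on the large parameters $d$, $K$ and $R$ that appear below.}
$$
\int_{\R^n}|Tf|^2w\leq C_s\int_{\R^n}|f|^2(Mw^s)^{1/s},\qquad s>1,
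$$
in which $w$ is an arbitrary weight and $M$ is the Hardy--Littlewood maximal operator.

To state the analogue for $S^\lambda$, set
$$
\CN w(x)=\sup_{P\ni x}\frac1{|P|}\int_Pw,\qquad \CN_sw=(\CN w^s)^{1/s},
$$
where $P$ ranges over rectangles of every size, eccentricity and orientation. Consider the inequality
\begin{equation}\label{SC}
\int_{\R^n}|S^\lambda f|^2w\leq C\int_{\R^n}|f|^2\,\CN_sw,
\end{equation}
with $C$ independent of $f$ and $w$. Control of this kind was proposed by Stein \cite{Stein} for $\lambda=0$ and by Córdoba \cite{Cor} for $\lambda>0$. Both proposals have several formulations. By \textit{Stein's conjecture} we mean that \eqref{SC} holds for $\lambda=0$ and all $s>1$. By \textit{Córdoba's conjecture} we mean that it holds for all $\lambda>0$ and all $s>1$. These statements are weaker than the versions that use $\CN$ itself, or a summable combination of Kakeya maximal operators of fixed eccentricity.

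Carbery, Romera and Soria \cite{CRS} proved Stein's conjecture for radial weights. For general weights, Carbery and Seeger \cite{CSe} and Lee, Rogers and Seeger \cite{LRS} obtained inequalities for $S^\lambda$ with other controlling operators.

There is a parallel question for the Fourier extension operator of a compact hypersurface $\Sigma\subset\R^n$,
$$
E_\Sigma g(x)=\int_\Sigma g(\xi)e(x\cdot\xi)\,d\sigma(\xi).
$$
Write $\|Xw\|_\infty$ for the supremum of the integrals of $w$ over lines. The \textit{local Mizohata--Takeuchi conjecture} for $\Sigma$ asserts that
\begin{equation}\label{MT}
\int_{B(0,R)}|E_\Sigma g|^2w\leq C_\varepsilon R^\varepsilon\|Xw\|_\infty\int_\Sigma|g|^2d\sigma
\end{equation}
for every $\varepsilon>0$. For the sphere and radial weights it holds with $\varepsilon=0$, by work of Barceló, Ruiz and Vega \cite{BRV} and of Carbery and Soria \cite{CSo}. For strictly convex $\Sigma$ with non-vanishing curvature, Carbery, Iliopoulou and Wang \cite{CIW} proved \eqref{MT} for $\varepsilon>\frac{n-1}{n+1}$.

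In the negative direction, Cairo \cite{Cairo} showed that \eqref{MT} with $\varepsilon=0$ fails by a factor $\log R$ whenever $\Sigma$ is not planar. A logarithmic loss is compatible with \eqref{MT} for $\varepsilon>0$, and with \eqref{SC} for $\lambda>0$ or $s>1$. Cairo and Zhang \cite{CZ} then obtained a power loss for a dense family of $C^k$ convex hypersurfaces. Their hypersurfaces are built to pass through many points of a projected lattice, so that construction does not treat a prescribed surface such as the sphere.

Our main result disproves both conjectures on multipliers. It also rules out the weak type inequality, at every Lebesgue exponent.

\begin{theorem}\label{main}
For each $1\leq p<\infty$ there is $\varepsilon_p>0$ with the following property. If $n\geq2$, $0\leq\lambda<\varepsilon_p$ and $1\leq s<1+\varepsilon_p$, then there is no constant $C<\infty$ such that
\begin{equation}\label{weak}
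\alpha^p\,w(\{|S^\lambda f|>\alpha\})\leq C\int_{\R^n}|f|^p\,\CN_sw
\end{equation}
holds for all $\alpha>0$, all $f\in C_c^\infty(\R^n)$ and all bounded weights $w$ of compact support.
\end{theorem}

Taking $p=2$ and using Chebyshev's inequality gives the following.

\begin{corollary}\label{cor}
Stein's conjecture and Córdoba's conjecture are false in every dimension $n\geq2$.
\end{corollary}

The same weights produce a power loss in \eqref{MT}, with no perturbation of the surface.

\begin{theorem}\label{MTthm}
There is an absolute constant $\varepsilon_0>0$ with the following property. Let $n\geq2$ and let $\Sigma\subset\R^n$ be a compact $C^3$ hypersurface, possibly with boundary, whose second fundamental form does not vanish identically. Then for arbitrarily large $R$ there are a bounded weight $w$ supported in $B(0,R)$ and $g\in L^2(\Sigma)$ such that
$$
\int_{\R^n}|E_\Sigma g|^2w\geq R^{\varepsilon_0}\|Xw\|_\infty\int_\Sigma|g|^2d\sigma>0.
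$$
\end{theorem}

The proof is a tensor power argument. We start from a fixed configuration on the parabola for which the conjectured bound fails by a large constant. It is a version of Cairo's example \cite{Cairo}, and the use of positive definite weights built from sums of points of the surface is hers. The $d$-th tensor power of this configuration fails by a factor exponential in $d$, but it lives in $\R^{2d}$.

We return to the plane by projecting a lattice of high rank, as Cairo and Zhang do in \cite{CZ}. Our lattice is the ring of integers of a totally real field of degree $d$. The projection is then a ring homomorphism, so it respects both the parabola and the lines. If the root discriminant is bounded, the projection costs only an absolute constant per factor, and the outcome can be seen at a scale $R=e^{O(d)}$.

The idea of converting a constant gain into a power gain with fields of large degree and bounded root discriminant is borrowed from the recent counterexamples to the unit distance conjecture \cite{OAI} and to the real sum-product conjecture \cite{BSSZ}.
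\\

\noindent\textbf{Structure of the paper.} The planar configuration is built in Section \ref{sec:local} and amplified in Section \ref{sec:fields}. Theorems \ref{main} and \ref{MTthm} are proved in Section \ref{sec:proofs}. Section \ref{sec:applications} gives consequences for thin annuli and for the Schrödinger equation, and Section \ref{sec:remarks} records what remains open.

\section{A positive definite function in the plane}\label{sec:local}

Let $\gamma(x)=(x,x^2)$. We need a positive definite function that is bounded below on many chords of the parabola, but has little mass on each line through the origin. It is essential that the constants in (i) and (ii) below do not depend on $N$.

\begin{lemma}\label{local}
For each integer $N\geq2$ there are $H\geq1$, a set $E\subset[0,H]$ of measure $N$, and a continuous, compactly supported, positive definite function $k:\R^2\to[0,2^N]$ with the following properties.
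\begin{enumerate}[(i)]
\item $k(\gamma(x)-\gamma(y))\geq1/16$ for all $x,y\in E$.
\item For each $v\in\R$ there are half-open intervals $I_0,I_1,I_2$ of length $4$ such that
$$
k(x,vx)\leq\chi_{I_0}(x)+\tfrac12\chi_{I_1}(x)+\tfrac12\chi_{I_2}(x),\qquad x\in\R.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Choose algebraically independent numbers $b_1,\dots,b_N\in(1,2)$. For $\nu\in\{-1,0,1\}^N$, let $|\nu|$ be the number of non-zero entries of $\nu$, and put $q_\nu=\sum_i\nu_i\gamma(b_i)$. Then
$$
\det(q_\nu,q_{\nu'})=\sum_{i\neq j}(\nu_i\nu'_j-\nu_j\nu'_i)\,b_ib_j^2.
$$
If $\nu,\nu'\neq0$ and $\nu'\neq\pm\nu$, then $\nu$ and $\nu'$ are linearly independent. Some coefficient on the right is then non-zero, and the monomials are distinct, so the determinant is non-zero.

Take a large $T\geq 1$ and set
$$
a_i=Tb_i,\qquad H=3T,\qquad E=\bigcup_{i=1}^N[a_i,a_i+1],\qquad p_\nu=\sum_i\nu_i\gamma(a_i).
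$$
For large $T$ the intervals are disjoint, so $|E|=N$. Let $Q_\nu=p_\nu+(-2,2)\times(-4H,4H)$. The linear map $(z_1,z_2)\mapsto(z_1/T,z_2/T^2)$ sends $Q_\nu$ to a box of diameter $O(1/T)$ centred at $q_\nu$. We may therefore fix $T$ so large that every line through the origin meets $Q_\nu$ for at most one pair $\pm\nu$ of non-zero indices.

Define
$$
\Lambda(z)=\Big(1-\frac{|z_1|}2\Big)_+\Big(1-\frac{|z_2|}{4H}\Big)_+,\qquad k(z)=\sum_\nu2^{-|\nu|}\Lambda(z-p_\nu).
$$
Then $0\leq k\leq\sum_\nu2^{-|\nu|}=2^N$. The function $k$ is positive definite because
$$
\widehat k(y)=\widehat\Lambda(y)\prod_{i=1}^N\big(1+\cos(2\pi\gamma(a_i)\cdot y)\big)\geq0.
$$

The term of $k$ with index $\nu$ is at most $2^{-|\nu|}\chi_{Q_\nu}$. On a line through the origin only the index $0$ and one pair $\pm\nu$ can contribute. This proves (ii).

For (i), let $x\in[a_i,a_i+1]$ and $y\in[a_j,a_j+1]$. We have $\gamma(a_i)-\gamma(a_j)=p_\nu$ for some $\nu$ with $|\nu|\leq2$. Both $\gamma(x)-\gamma(a_i)$ and $\gamma(y)-\gamma(a_j)$ lie in $[0,1]\times[0,2H]$. Hence $\Lambda(\gamma(x)-\gamma(y)-p_\nu)\geq1/4$, and (i) follows.
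\end{proof}

\section{Amplification by number fields}\label{sec:fields}

The only deep result that we use is the existence of infinite class field towers, due to Golod and Shafarevich. Martinet gave explicit totally real examples.

\begin{theorem}[\cite{GS,Mar}]\label{tower}
There is an absolute constant $\rho<\infty$ such that there exist totally real number fields of arbitrarily large degree $d$ with discriminant at most $\rho^d$.
\end{theorem}

Let $F\subset\R$ be such a field, let $\CO$ be its ring of integers, and let $\sigma_1,\dots,\sigma_d:F\to\R$ be its embeddings, with $\sigma_1$ the inclusion. The image of $\CO$ under $(\sigma_1,\dots,\sigma_d)$ is a lattice in $\R^d$. Its covolume is the square root of the discriminant, so it is at most $\rho^{d/2}$. We write $\|\alpha\|=\max_j|\sigma_j\alpha|$.

\begin{lemma}\label{integers}
\begin{enumerate}[(i)]
\item If $\alpha\in\CO\setminus\{0\}$ and $\|\alpha\|\leq L$, where $L\geq1$, then $|\alpha|\geq L^{-d}$.
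\item If $I_1,\dots,I_d$ are half-open intervals of the same integer length $l$, then at most $l^d$ elements $\alpha\in\CO$ satisfy $\sigma_j\alpha\in I_j$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
A non-zero $\alpha\in\CO$ satisfies $\prod_j|\sigma_j\alpha|\geq1$. This gives (i). Applied to differences, it shows that a half-open unit cube contains at most one point of the lattice, which gives (ii).
\end{proof}

The next proposition is the core of the paper. It provides a weight whose averages along long non-horizontal segments are bounded, and which nevertheless detects the large values of an exponential sum on the parabola.

\begin{proposition}\label{core}
For each $A>1$ there are $B\geq2$ and arbitrarily large integers $d$ for which the following holds, with $K=B^d$. There exist a set $\Xi\subset\R$ of finite cardinality $J$ and a trigonometric polynomial $W$ on $\R^2$, with real frequencies, such that:
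\begin{enumerate}[(i)]
\item $A^d\leq J\leq K$, the set $\Xi$ is a $K^{-1}$-separated subset of $[-K,K]$, and $0\leq W\leq K$;
\item for all $x_0,v\in\R$ and every interval $I$ of length at least $K$,
$$
\frac1{|I|}\int_IW(x_0+vt,t)\,dt\leq2;
$$
\item if $u(x,t)=\sum_{\xi\in\Xi}e(\xi x+\xi^2t)$, then for every axis-parallel rectangle $P$ with both sides of length at least $K$,
$$
\frac1{|P|}\int_P|u|^2W\geq\frac12\,128^{-d}J^2.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Fix an integer $N\geq\max\{2,A\sqrt\rho\}$ and take $H$, $E$, $k$ from Lemma \ref{local}. Let $F$ be a field of degree $d$ given by Theorem \ref{tower}.

\medskip
\noindent\textit{The frequencies.} For $\theta\in\R^d$ consider
$$
\Xi=\{\xi\in\CO:\sigma_j\xi-\theta_j\in E\text{ for all }j\}.
$$
The average of $\#\Xi$ over $\theta$ in a fundamental domain of the lattice equals $|E|^d$ divided by the covolume. This is at least $N^d\rho^{-d/2}\geq A^d$. Fix $\theta$ with $J=\#\Xi\geq A^d$. After translating $\theta$ by a lattice vector we may assume that $0\in\Xi$. Then $\theta_j\in[-H,0]$ for all $j$, and $\|\xi\|\leq H$ for all $\xi\in\Xi$.

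\medskip
\noindent\textit{The weight.} Define additive homomorphisms $\pi_j:\CO^2\to\R^2$ and a function $c:\CO^2\to[0,\infty)$ by
$$
\pi_j(z)=(\sigma_jz_1,\ \sigma_jz_2-2\theta_j\sigma_jz_1),\qquad c(z)=\prod_{j=1}^dk(\pi_j(z)).
$$
Since $k$ has compact support and $|\theta_j|\leq H$, there is an integer $L\geq2H$, independent of $d$, such that
\begin{equation}\label{house}
\|z_1\|,\|z_2\|\leq L\qquad\text{for }z\in\supp c.
\end{equation}
By Lemma \ref{integers}(ii), the support of $c$ is finite and
\begin{equation}\label{mass}
m:=\sum_zc(z)\leq\big(2^N(2L+1)^2\big)^d.
\end{equation}
Put
$$
W(x,t)=8^{-d}\sum_{z\in\CO^2}c(z)\,e(z_1x+z_2t).
$$
As a product of positive definite functions, $c$ is positive definite on the discrete group $\CO^2$. By Bochner's theorem, $\sum_zc(z)\chi(z)\geq0$ for every character $\chi$ of that group. The map $z\mapsto e(z_1x+z_2t)$ is such a character, and so $0\leq W\leq m$.

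\medskip
\noindent\textit{Chords and lines.} For $\xi,\eta\in\Xi$, the multiplicativity of $\sigma_j$ gives
$$
\pi_j(\gamma(\xi)-\gamma(\eta))=\gamma(\sigma_j\xi-\theta_j)-\gamma(\sigma_j\eta-\theta_j).
$$
It follows from Lemma \ref{local}(i) that
\begin{equation}\label{chords}
c(\gamma(\xi)-\gamma(\eta))\geq16^{-d},\qquad\xi,\eta\in\Xi.
\end{equation}

We also claim that
\begin{equation}\label{lines}
\sum_{z\in\CO^2:\,z_2=\mu z_1}c(z)\leq8^d\qquad\text{for every }\mu\in F.
\end{equation}
Indeed, with $v_j=\sigma_j\mu-2\theta_j$, the sum is at most
$$
\sum_{\alpha\in\CO}\prod_{j=1}^dk(\sigma_j\alpha,v_j\sigma_j\alpha).
$$
Apply Lemma \ref{local}(ii) to each factor and expand the product. The result is a positive combination of indicators of half-open cubes of side $4$, whose coefficients add up to $2^d$. Each cube contains at most $4^d$ lattice points by Lemma \ref{integers}(ii). This proves \eqref{lines}.

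\medskip
\noindent\textit{Proof of (i).} Let $\kappa=(2L)^{-1}(2L^2)^{-d}$. By \eqref{mass} we may choose $B\geq 2$, independently of $d$, so that $K=B^d$ satisfies
\begin{equation}\label{Kchoice}
K\geq(2L+1)^d,\qquad K\geq m/\kappa,\qquad K\geq2m\,(256L)^d.
\end{equation}
Then (i) follows from Lemma \ref{integers}, since the elements of $\Xi$ and their differences satisfy $\|\cdot\|\leq L$, and $W\leq m$.

\medskip
\noindent\textit{Proof of (ii).} Given $v\in\R$, call $z\in\supp c$ \textit{resonant} if $|z_2+vz_1|<\kappa$. If $z$ and $z'$ are resonant, the algebraic integer
$$
\alpha=z_1z_2'-z_2z_1'=z_1(z_2'+vz_1')-z_1'(z_2+vz_1)
$$
satisfies $\|\alpha\|\leq2L^2$ and $|\alpha|<2L\kappa=(2L^2)^{-d}$, by \eqref{house}. Lemma \ref{integers}(i) forces $\alpha=0$. The same lemma shows that a resonant $z$ with $z_1=0$ is zero. Consequently all resonant points lie on one line $z_2=\mu z_1$ with $\mu\in F$.

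By \eqref{lines}, the resonant terms contribute at most $1$ to the average in (ii). For any other $z\in\supp c$, the average of $e((z_2+vz_1)t)$ over $I$ has modulus at most $(\kappa|I|)^{-1}$. These terms contribute at most $m/(\kappa K)\leq1$.

\medskip
\noindent\textit{Proof of (iii).} Expand
$$
|u|^2W(x,t)=8^{-d}\sum_{\xi,\eta\in\Xi}\sum_zc(z)\,e\big((z+\gamma(\eta)-\gamma(\xi))\cdot(x,t)\big).
$$
By \eqref{chords}, the terms of frequency zero add up to at least $128^{-d}J^2$. By \eqref{house} and \eqref{chords}, every other frequency has a non-zero coordinate $\alpha\in\CO$ with $\|\alpha\|\leq2L$, so that $|\alpha|\geq(2L)^{-d}$. The average of the corresponding exponential over $P$ has modulus at most $(2L)^d/K$. The total contribution of these terms is at most
$$
J^2m(2L)^d/K\leq\tfrac12\,128^{-d}J^2,
$$
by \eqref{Kchoice}. This proves (iii).
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{MTthm}}\label{sec:proofs}

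All the quantities in Proposition \ref{core} are polynomial in $K$. We can therefore rescale the frequencies onto an arc so short that the surface cannot be distinguished from a parabola, and still work at a scale that is polynomial in $K$.

Fix $A\geq256$ and $a>0$, both to be chosen later, and apply Proposition \ref{core} with $d$ large. Define $\beta\in(0,1]$ by $B^\beta=2$, so that $2^d=K^\beta$. The number $\beta$ depends only on $A$. Set
$$
R=K^{100},\qquad\tau=K^{-40},\qquad\Omega=[-R/K,R/K]^{n-1}\times[-R,R],
$$
and define, for $x\in\R^n$,
$$
U(x)=u(\tau x_1,a\tau^2x_n),\qquad w(x)=\chi_\Omega(x)\,W(\tau x_1,a\tau^2x_n).
$$

\begin{lemma}\label{rescaled}
For large $d$ we have $0\leq w\leq K$, $w(\Omega)\leq2|\Omega|$, $\|Xw\|_\infty\lesssim R$, and
\begin{equation}\label{energy}
\int_{\R^n}|U|^2w\geq\frac12\,128^{-d}J^2|\Omega|.
\end{equation}
Moreover, $\CN w(x)\lesssim1$ whenever $\operatorname{dist}(x,\Omega)\geq R$.
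\end{lemma}

\begin{proof}
The image of $\Omega$ under $x\mapsto(\tau x_1,a\tau^2x_n)$ is a rectangle with sides $2K^{59}$ and $2aK^{20}$, both of which exceed $K$ for large $d$. Hence \eqref{energy} follows from Proposition \ref{core}(iii), and $w(\Omega)\leq2|\Omega|$ follows from Proposition \ref{core}(ii) with $v=0$.

Let $\ell$ be a line with unit direction $\omega$. If $|\omega_n|\leq1/2$, then $\ell\cap\Omega$ has length $O(R/K)$. Since $w\leq K$, we get $\int_\ell w\lesssim R$. If $|\omega_n|>1/2$, parametrise $\ell$ by $x_n\in[-R,R]$. The coordinate $x_1$ is then an affine function of $x_n$, and Proposition \ref{core}(ii) gives $\int_\ell w\leq8R$.

Finally, suppose that $\operatorname{dist}(x,\Omega)\geq R$ and let $P$ be a rectangle containing $x$. Let $r(\omega)$ be the length of the part of the ray $x+\R_+\omega$ that lies in $P$. In polar coordinates centred at $x$, only directions with $r(\omega)\geq R$ contribute to $\int_Pw$. Therefore
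$$
\int_Pw\leq\|Xw\|_\infty\int_{\{r(\omega)\geq R\}}r(\omega)^{n-1}d\omega\lesssim\int_{\mathbb S^{n-1}}r(\omega)^nd\omega=n|P|. \qedhere
$$
\end{proof}

For the multiplier we place the function at distance $R$ from the weight, where $\CN w$ is bounded. The tail of the kernel then carries it to $\Omega$.

\begin{proof}[Proof of Theorem \ref{main}]
Take $a=1/2$ and $A=(256\cdot32^p)^2$. We prove the theorem with
$$
\varepsilon_p=\frac{\beta}{1+100p}.
$$
In particular $0\leq\lambda<1$.

Fix $\varphi_0\in C_c^\infty((-2,2)^{n-1})$ equal to $1$ on $[-1,1]^{n-1}$, and a non-negative, non-zero $\psi\in C_c^\infty((2,3))$. Let $\varphi=\varphi_0\otimes\psi$, and let $D$ be the diagonal matrix with entries $K/R,\dots,K/R,1/R$, so that $D\Omega=[-1,1]^n$. Our function is
$$
f(x)=e(-x_n)U(x)\varphi(Dx)=\sum_{\xi\in\Xi}e(\omega_\xi\cdot x)\varphi(Dx),
$$
where
$$
\omega_\xi=(\tau\xi,0,\dots,0,-1+\tau^2\xi^2/2).
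$$

\medskip
\noindent\textit{The right-hand side of \eqref{weak}.} The function $f$ is supported in the box $\Omega^*=D^{-1}([-2,2]^{n-1}\times[2,3])$. This box has volume comparable to $|\Omega|$ and lies at distance $R$ from $\Omega$.

The frequencies of $U$ in the variable $x_1$ are $\tau/K$-separated. Expanding $|U|^2$ and integrating in $x_1$ gives
$$
\frac1{|\Omega^*|}\int_{\Omega^*}|U|^2\leq J+J^2\frac{K^2}{\tau R}\leq2J.
$$
Using Hölder's inequality if $p\leq2$, and the bound $|U|\leq J$ if $p\geq2$, we obtain
$$
\int_{\R^n}|f|^p\lesssim J^{\max\{p/2,\,p-1\}}|\Omega|\leq J^{p-1/2}|\Omega|.
$$
Since $w^s\leq K^{s-1}w$, Lemma \ref{rescaled} shows that $\CN_sw\lesssim K^{s-1}$ on $\Omega^*$. Hence
\begin{equation}\label{RHS}
\int_{\R^n}|f|^p\,\CN_sw\lesssim K^{s-1}J^{p-1/2}|\Omega|.
\end{equation}

\medskip
\noindent\textit{An asymptotic formula for $S^\lambda f$.} By Fourier inversion,
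$$
R^\lambda S^\lambda f(x)=\sum_{\xi\in\Xi}e(\omega_\xi\cdot x)\int_{\R^n}\big(R(1-|\omega_\xi+D\eta|^2)\big)_+^\lambda\,\widehat\varphi(\eta)\,e(\eta\cdot Dx)\,d\eta.
$$
As $|\omega_\xi|^2=1+\tau^4\xi^4/4$, we have $R(1-|\omega_\xi+D\eta|^2)=2\eta_n+r_\xi(\eta)$, where
$$
r_\xi(\eta)=-\tfrac14R\tau^4\xi^4-2\tau K\xi\eta_1-\tau^2\xi^2\eta_n-R|D\eta|^2.
$$
Because $|\xi|\leq K$, this satisfies $|r_\xi(\eta)|\lesssim K^{-38}(1+|\eta|^2)$. We claim that
\begin{equation}\label{symbol}
\int_{\R^n}\big|(2\eta_n+r_\xi(\eta))_+^\lambda-(2\eta_n)_+^\lambda\big|\,|\widehat\varphi(\eta)|\,d\eta\lesssim K^{-10}.
\end{equation}
The difference in the integrand is $O(1+|\eta|^2)$, and $\widehat\varphi$ is a Schwartz function. So the regions $|\eta|>K$ and $|\eta_n|\leq K^{-10}$ contribute $O(K^{-10})$. In the remaining region $|r_\xi(\eta)|\lesssim K^{-36}$, which is less than $|\eta_n|$. There the mean value theorem bounds the difference by $|r_\xi(\eta)||\eta_n|^{\lambda-1}\lesssim K^{-26}$. This proves \eqref{symbol}.

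Summing over the $J\leq K$ frequencies, we find that
\begin{equation}\label{asymptotic}
R^\lambda S^\lambda f(x)=e(-x_n)U(x)\,\psi_\lambda(x_n/R)+O(K^{-9}),\qquad x\in\Omega,
\end{equation}
where $\psi_\lambda(y)=\int_0^\infty(2\eta)^\lambda\widehat\psi(\eta)e(\eta y)\,d\eta$. Inserting a factor $e^{-\delta\eta}$ and letting $\delta\to0^+$ shows that, for $|y|\leq1$,
$$
\psi_\lambda(y)=\frac{2^\lambda\Gamma(1+\lambda)}{(2\pi i)^{1+\lambda}}\int_2^3\frac{\psi(t)}{(t-y)^{1+\lambda}}\,dt.
$$
In particular $|\psi_\lambda|\gtrsim1$ on $[-1,1]$.

\medskip
\noindent\textit{The left-hand side of \eqref{weak}.} Let $Z=\{x\in\Omega:|U(x)|\geq32^{-d}J\}$. Since $w(\Omega)\leq2|\Omega|$, the complement of $Z$ contributes at most
$$
2\cdot1024^{-d}J^2|\Omega|\leq\tfrac14\,128^{-d}J^2|\Omega|
$$
to the integral in \eqref{energy}. As $|U|\leq J$, it follows that $w(Z)\geq\frac14\,128^{-d}|\Omega|$.

We have $32^{-d}J\geq1$. For large $d$, formula \eqref{asymptotic} therefore gives $|S^\lambda f|>\alpha$ on $Z$, where $\alpha=c_0R^{-\lambda}32^{-d}J$ and $c_0>0$ is independent of $d$. Thus
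$$
\alpha^p\,w(\{|S^\lambda f|>\alpha\})\gtrsim R^{-p\lambda}(128\cdot32^p)^{-d}J^p|\Omega|.
$$
Comparing with \eqref{RHS} and using $J\geq A^d$, we see that any constant $C$ in \eqref{weak} must satisfy
$$
C\gtrsim\frac{J^{1/2}}{(128\cdot32^p)^d}\,K^{1-s}R^{-p\lambda}\geq K^{\beta-(s-1)-100p\lambda}.
$$
The exponent is positive by the choice of $\varepsilon_p$, and $K$ is arbitrarily large. Hence no such constant exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MTthm}]
The statement is invariant under rigid motions of $\Sigma$. We may thus assume that $\Sigma$ contains the graph of a $C^3$ function $h$, defined near $0\in\R^{n-1}$, such that
$$
h(0)=0,\qquad\nabla h(0)=0,\qquad h(t\mathbf e_1)=at^2+O(|t|^3)
$$
for some $a>0$. Here $\mathbf e_1$ is the first coordinate vector. We use this value of $a$, and we take $A=256$, so that $\beta$ is an absolute constant.

Let $b=K/(10R)$ and $Q=[-b,b]^{n-1}$. The cubes $\tau\xi\mathbf e_1+Q$, for $\xi\in\Xi$, are disjoint because $\tau/K>2b$. Put
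$$
G=|Q|^{-1}\sum_{\xi\in\Xi}\chi_{\tau\xi\mathbf e_1+Q},
$$
and define $g$ on $\Sigma$ by letting $g\,d\sigma$ be the lift of $G(\zeta)\,d\zeta$ to the graph of $h$. Then
\begin{equation}\label{gnorm}
\int_\Sigma|g|^2d\sigma\leq\int_{\R^{n-1}}|G|^2=\frac J{|Q|}\lesssim\frac{J|\Omega|}R.
\end{equation}

For $\xi\in\Xi$ and $\eta\in Q$, Taylor's theorem gives
$$
R\,|h(\tau\xi\mathbf e_1+\eta)-a\tau^2\xi^2|\lesssim R\tau^3K^3+R\tau Kb\lesssim K^{-17}.
$$
Since $J\leq K$, it follows that
$$
E_\Sigma g(x)=U(x)\prod_{j=1}^{n-1}\frac{\sin(2\pi bx_j)}{2\pi bx_j}+O(K^{-16}),\qquad x\in\Omega.
$$
The product is bounded below on $\Omega$, because $|bx_j|\leq1/10$ there. By Lemma \ref{rescaled}, the bound $J\geq256^d$ and \eqref{gnorm},
$$
\int_{\R^n}|E_\Sigma g|^2w\gtrsim128^{-d}J^2|\Omega|\geq2^dJ|\Omega|\gtrsim R^{\beta/100}\|Xw\|_\infty\int_\Sigma|g|^2d\sigma.
$$
For large $d$ the weight is supported in $B(0,2R)$. The theorem follows with $\varepsilon_0=\beta/200$, and with $2R$ in place of $R$.
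\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Multipliers on thin annuli}

Córdoba's conjecture is often stated at a single scale. For $\Phi\in C_c^\infty((1/2,2))$ and $0<\delta\leq1$, let $T_\delta^\Phi$ be the operator with multiplier $\Phi((1-|\xi|^2)/\delta)$. The single scale statement is that
\begin{equation}\label{annulus}
\int_{\R^n}|T_\delta^\Phi f|^2w\leq C_{\Phi,\varepsilon}\,\delta^{-\varepsilon}\int_{\R^n}|f|^2\,\CN w
\end{equation}
for every $\varepsilon>0$.

\begin{corollary}
Let $n\geq2$ and $0<\varepsilon<\varepsilon_2$, with $\varepsilon_2$ as in Theorem \ref{main}. Then \eqref{annulus} fails for some $\Phi$.
\end{corollary}

\begin{proof}
Choose $\Phi_0\in C_c^\infty((1/2,2))$ with $\sum_{j\geq0}\Phi_0(2^jt)=1$ for $0<t\leq1$, and put $\Phi(t)=t^\varepsilon\Phi_0(t)$. Then $S^\varepsilon=\sum_{j\geq0}2^{-j\varepsilon}T^\Phi_{2^{-j}}$. By the triangle inequality in $L^2(w)$, the estimate \eqref{annulus} would imply \eqref{SC} with $\lambda=\varepsilon$ and $s=1$. This contradicts Theorem \ref{main}.
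\end{proof}

\subsection{The Schrödinger equation}

For $m\geq1$, consider the free Schrödinger evolution, normalised as
$$
\mathcal Uf(y,t)=\int_{\R^m}\widehat f(\xi)\,e(y\cdot\xi+t|\xi|^2)\,d\xi.
$$
The integrals of a weight along classical trajectories do not control its weighted norm, even if one allows a small loss of derivatives.

\begin{corollary}
Let $m\geq1$ and $0\leq\varepsilon<\varepsilon_0$. There is no constant $C<\infty$ such that
$$
\int_{-1}^1\int_{\R^m}|\mathcal Uf|^2V\,dy\,dt\leq C\Big(\sup_{y,v\in\R^m}\int_{-1}^1V(y+tv,t)\,dt\Big)\|f\|_{H^\varepsilon}^2
$$
holds for all $f\in H^\varepsilon(\R^m)$ and all bounded Borel weights $V$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{MTthm} to $\Sigma=\{(\zeta,|\zeta|^2):|\zeta|\leq1\}\subset\R^{m+1}$, and write $g\,d\sigma$ as the lift of $G(\zeta)\,d\zeta$. Put $\widehat f(\xi)=G(R^{-1/2}\xi)$ and $V(y,t)=w(R^{1/2}y,Rt)$. Then $\mathcal Uf(y,t)=R^{m/2}E_\Sigma g(R^{1/2}y,Rt)$, so the left-hand side equals $R^{m/2-1}\int|E_\Sigma g|^2w$. The supremum on the right is at most $R^{-1}\|Xw\|_\infty$, and $\|f\|_{H^\varepsilon}^2\lesssim R^{m/2+\varepsilon}\|g\|_2^2$. Hence $C\gtrsim R^{\varepsilon_0-\varepsilon}$ for arbitrarily large $R$.
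\end{proof}

\section{Further remarks}\label{sec:remarks}

\subsection{The role of the parabola}

We do not look for algebraic points on the sphere. The parabola is used because each $\xi\in\CO$ gives a lattice point $\gamma(\xi)$ on it, while a line $z_2=\mu z_1$ has at most one lattice point above $\xi$. Thus the lattice does not favour these lines over the curve, and the gain in Lemma \ref{local} survives the projection.

The exception is the line $z_1=0$, which is not covered by \eqref{lines}. It corresponds to integrating $W$ horizontally. This is why $\Omega$ is shorter by a factor $K$ in the horizontal directions.

\subsection{The size of the exponents}

The constants $\varepsilon_p$ and $\varepsilon_0$ are very small, and we have not tried to optimise them. We do not determine the set of pairs $(\lambda,s)$ for which \eqref{SC} holds. In particular, Theorem \ref{main} says nothing about the disc multiplier when $s$ is large. For the sphere, the infimum of the exponents $\varepsilon$ admissible in \eqref{MT} lies between $\varepsilon_0$ and the value $\frac{n-1}{n+1}$ from \cite{CIW}.

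Our examples concern arbitrary weights. They do not contradict the Bochner--Riesz, restriction or Kakeya conjectures on Lebesgue space bounds.

\end{document}
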